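\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,tikz-cd}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Kt}{K^{\mathrm{top}}}
\newcommand{\Cpt}{\mathcal{K}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cl}[1]{\overline{#1}}

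\title{Karoubi's conjecture for \(K_{-1}\) of C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  In 1979, Karoubi showed that the algebraic \(K_{-1}\) of a C*-algebra
  surjects onto its topological counterpart,
  and he conjectured that the two groups coincide.
  We prove this conjecture, also for nonclosed ideals,
  by showing that the comparison map is injective
  for every real Banach algebra.
  We also show that for Banach algebras
  its surjectivity can detect quasi-analyticity,
  and that in degree~\(-2\) any tracial state obstructs surjectivity.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The algebraic and topological \(K\)-groups of a Banach algebra~\(A\)
are related by a comparison map
\[
  c\colon K_{*}(A)\to\Kt_{*}(A).
\]
It is bijective in degree~\(0\).
In degrees \(1\) and~\(-2\) it fails to be so already for \(A=\CC\).
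For the degree~\(-1\),
Karoubi~\cite{Karoubi79} proved that \(c\) is surjective for C*-algebras
and expected more
(see also the accounts of negative \(K\)-theory
in~\cite{Rosenberg97,Rosenberg05}):

\begin{conjecture}[Karoubi]\label{karoubi}
  For every C*-algebra~\(A\),
  the map \(c\colon K_{-1}(A)\to\Kt_{-1}(A)\) is an isomorphism.\footnote{This
    is not the better-known conjecture of Karoubi on stable C*-algebras,
    which was settled in~\cite{SuslinWodzicki92,KaroubiWodzicki13}.}
\end{conjecture}

The target is the usual operator \(K\)-group \(\Kt_{1}(A)\)
in the complex case and \(\Kt_{7}(A)\) in the real case.
The conjecture is known for stable C*-algebras
by Karoubi~\cite{Karoubi79},
for properly infinite ones by Corti\~nas--Phillips~\cite{CortinasPhillips},
and for commutative complex ones by Corti\~nas--Thom~\cite{CortinasThom12}.
For general~\(A\), Aoki~\cite{Aoki} proved that \(K_{-1}\) is homotopy invariant,
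as predicted by Rosenberg,
but did not determine this group.
We determine it, and we allow nonclosed ideals as well:

\begin{Theorem}\label{main}
  Conjecture~\ref{karoubi} holds for all real and complex C*-algebras.
  More generally, if \(I\) is an ideal of a C*-algebra
  and \(\cl{I}\) is its closure, then the composite
  \[
    K_{-1}(I)\to K_{-1}(\cl{I})\xrightarrow{c}\Kt_{-1}(\cl{I})
  \]
  is an isomorphism.
\end{Theorem}

\begin{example}
  The group \(K_{-1}\) is zero for complex AF algebras,
  \(\ZZ^{2}\) for the irrational rotation algebras,
  and \(\ZZ^{n}\) for the reduced C*-algebra
  of the free group on \(n\)~generators.
  It does not change when a C*-algebra is replaced by its Pedersen ideal.
\end{example}

The missing half of the conjecture turns out not to need an involution:

\begin{Theorem}\label{inj}
  For every real Banach algebra~\(A\),
  the map \(c\colon K_{-1}(A)\to\Kt_{-1}(A)\) is injective.
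\end{Theorem}

\begin{remark}
  Since \(\Kt\) is homotopy invariant and commutes with inductive limits,
  Theorem~\ref{inj} implies, for real Banach algebras,
  both the homotopy invariance theorem and the semicontinuity theorem
  of~\cite{Aoki}.
  In the other direction,
  the case of C*-algebras in Theorem~\ref{inj} can be obtained
  by applying his semicontinuity theorem to \((\Mat_{n}(A))_{n}\)
  and then quoting Karoubi's result on stable algebras.
  We give a direct proof that uses neither.
\end{remark}

Rosenberg also conjectured that \(c\) is an isomorphism
with finite coefficients in all nonnegative degrees
for every C*-algebra;
see~\cite[page~458]{Rosenberg90} and the introduction of~\cite{AokiSolid}.
We obtain the lowest degree of that conjecture:

\begin{corollary}\label{cor}
  On C*-algebras,
  \(K_{-1}\) commutes with inductive limits
  and is invariant under tensoring with the compact operators.
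  Moreover, \(K_{0}(A;\ZZ/m)\to\Kt_{0}(A;\ZZ/m)\) is an isomorphism
  for every C*-algebra~\(A\) and every \(m\geq1\).
\end{corollary}

The method comes from~\cite{Aoki},
which in turn builds on Drinfeld's description of~\(K_{-1}\) in~\cite{Drinfeld06}.
One writes \(A\) as a corner~\(eBe\) of a Banach algebra~\(B\)
with trivial \(K\)-theory
and divides~\(B\) by the \emph{nonclosed} ideal \(I=BeB\).
Then \(K_{-1}(A)\) becomes \(K_{0}(B/I)\),
and the ring \(\cl{I}/I\) is radical.
Aoki uses this to control filtered colimits.
We use it to compare the two theories:
The quotient \(B/\cl{I}\) deloops topological \(K\)-theory,
so that \(c\) is modeled by the map
\(K_{0}(B/I)\to K_{0}(B/\cl{I})\).

Neither the hypothesis nor the degree in Theorem~\ref{main} can be relaxed.
We write \(\TT\) for the unit circle.

\begin{Theorem}\label{sharp}
  The following hold.
  \begin{enumerate}
    \item
      For \(0<s\leq2\), let \(A_{s}\) be the Banach algebra
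      of functions \(\sum_{n\in\ZZ}a_{n}z^{n}\colon\TT\to\CC\)
      with \(\sum_{n}|a_{n}|\exp\bigl(|n|/\log^{s}(3+|n|)\bigr)<\infty\).
      Then \(\Kt_{-1}(A_{s})\simeq\ZZ\),
      whereas \(K_{-1}(A_{s})\) is~\(\ZZ\) for \(s>1\) and~\(0\) for \(s\leq1\).
    \item
      The map \(c\colon K_{-2}(A)\to\Kt_{-2}(A)\) is not surjective
      for any unital complex C*-algebra~\(A\) that has a tracial state.
  \end{enumerate}
\end{Theorem}

\begin{remark}
  Theorem~\ref{inj} does not extend to degree~\(-2\) either.
  Aoki~\cite{Aoki} gives a sequence of commutative Banach algebras~\(A_{n}\)
  with colimit~\(A\)
  for which \(\varinjlim_{n}K_{-2}(A_{n})\to K_{-2}(A)\) has a kernel.
  As \(\Kt\) commutes with this colimit,
  \(c\) has a kernel for some~\(A_{n}\).
  We do not know whether \(c\) is injective in degree~\(-2\)
  for all C*-algebras.
\end{remark}

\subsection*{Organization}

Section~\ref{s:rec} fixes conventions
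and collects what we need on negative \(K\)-groups.
Section~\ref{s:zero} compares the quotients by an ideal and by its closure.
Section~\ref{s:cone} sets up the delooping,
from which Theorems~\ref{main} and~\ref{inj} are deduced
in Section~\ref{s:one}.
Theorem~\ref{sharp} is proven in Section~\ref{s:sharp},
using a vanishing theorem recalled in Section~\ref{s:semi}.

\section{Recollection: negative \texorpdfstring{\(K\)}{K}-groups}\label{s:rec}

Rings and algebras need not be unital.
Banach algebras and C*-algebras are real,
which includes the complex ones.
Ideals are two-sided.
Ideals of algebras are linear subspaces, but they need not be closed.

For a ring~\(R\), the group \(K_{0}(R)\) is the kernel of
\(K_{0}(\ZZ\oplus R)\to K_{0}(\ZZ)\), where \(\ZZ\oplus R\) is the unitization.
This functor commutes with filtered colimits
and inverts surjections with nilpotent kernel.
The lower groups are described as follows;
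see~\cite[Chapter~XII]{Bass68} or~\cite[Section~III.4]{Weibel13}:

\begin{theorem}[Bass]\label{bass}
  For \(n\leq0\), the group \(K_{n-1}(R)\) is naturally the cokernel of
  \[
    K_{n}(R[t])\oplus K_{n}(R[t^{-1}])\to K_{n}(R[t,t^{-1}]).
  \]
  Every ideal \(I\subset R\) gives a natural long exact sequence
  \[
    K_{0}(I)\to K_{0}(R)\to K_{0}(R/I)\xrightarrow{\partial}
    K_{-1}(I)\to K_{-1}(R)\to K_{-1}(R/I)\xrightarrow{\partial}\dotsb.
  \]
\end{theorem}

Topological \(K\)-theory has the analogous sequence
for closed ideals of Banach algebras.
On C*-algebras, it commutes with inductive limits
and inverts the corner embedding \(A\to A\otimes\Cpt\),
where \(\Cpt\) denotes the compact operators.
We use only the following properties of~\(c\);
see~\cite{Karoubi79} or~\cite[Section~2]{KaroubiWodzicki13}:

\begin{theorem}[Karoubi]\label{comparison}
  For \(n\leq0\), the map \(c\colon K_{n}\to\Kt_{n}\)
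  is a natural transformation on Banach algebras.
  It is the identity for \(n=0\)
  and commutes with the boundary maps associated to closed ideals.
\end{theorem}

\begin{remark}\label{unital}
  Both \(K_{-1}(\RR)\) and \(\Kt_{-1}(\RR)\) vanish.
  By the split extension \(A\to\RR\oplus A\to\RR\),
  neither \(K_{-1}(A)\) nor \(\Kt_{-1}(A)\) changes
  when we adjoin a unit to~\(A\).
\end{remark}

\section{\texorpdfstring{\(K_{0}\)}{K0} of nonclosed quotients}\label{s:zero}

This section contains the two analytic inputs.
The first is taken from~\cite[Section~3]{Aoki}.
The second is the point at which we use the C*-structure.

\begin{theorem}\label{radical}
  For an ideal~\(I\) of a Banach algebra,
  \(K_{0}(\cl{I}/I)\) vanishes.
\end{theorem}

\begin{theorem}\label{lift}
  For an ideal~\(I\) of a unital C*-algebra~\(B\),
  the map \(K_{0}(B/I)\to K_{0}(B/\cl{I})\) is surjective.
\end{theorem}

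\begin{proof}[Proof of Theorem~\ref{radical}]
  Put \(N=\cl{I}/I\).
  An element of \(\Mat_{n}(N)\) has a representative
  \(a\in\Mat_{n}(\cl{I})\) of norm less than~\(1\),
  because \(\Mat_{n}(I)\) is dense in \(\Mat_{n}(\cl{I})\).
  The Neumann series inverts \(1+a\) inside \(1+\Mat_{n}(\cl{I})\).
  Hence every element of \(1+\Mat_{n}(N)\) is invertible.

  Let \(p\in\Mat_{n}(\ZZ\oplus N)\) be an idempotent
  with scalar part \(p_{0}\in\Mat_{n}(\ZZ)\).
  The element \(u=pp_{0}+(1-p)(1-p_{0})\)
  lies in \(1+\Mat_{n}(N)\) and satisfies \(pu=up_{0}\).
  Thus \([p]=[p_{0}]\), which shows \(K_{0}(N)=0\).
\end{proof}

For Theorem~\ref{lift}, we need the observation
underlying Pedersen's minimal dense ideal~\cite[Section~5.6]{Pedersen79}:

\begin{lemma}\label{local}
  Let \(I\) be an ideal of a Banach algebra~\(B\).
  If \(x\in B\) satisfies \(xk=x\) for some \(k\in\cl{I}\), then \(x\in I\).
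\end{lemma}

\begin{proof}
  Choose \(k'\in I\) with \(\lVert k-k'\rVert<1\).
  Then \(u=1-k+k'\) is invertible in \(\RR\oplus B\) and \(xu=xk'\).
  So \(x=xk'u^{-1}\) belongs to~\(I\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lift}]
  As \(B/\cl{I}\) is a unital C*-algebra,
  its \(K_{0}\) is generated by projections \(p\in\Mat_{n}(B/\cl{I})\).
  Lift such a~\(p\) to a self-adjoint element \(h\in\Mat_{n}(B)\).
  Choose continuous functions \(g,\psi\colon\RR\to[0,1]\) such that
  \begin{itemize}
    \item \(g=0\) on \((-\infty,1/3]\) and \(g=1\) on \([2/3,\infty)\), and
    \item \(\psi=1\) on \([1/3,2/3]\) and \(\psi(0)=\psi(1)=0\).
  \end{itemize}
  Then \(g(h)\) lifts \(g(p)=p\),
  and \(k=\psi(h)\) lies in \(\Mat_{n}(\cl{I})\) because \(\psi(p)=0\).
  The element \(x=g(h)^{2}-g(h)\) satisfies \(xk=x\),
  so it lies in \(\Mat_{n}(I)\) by Lemma~\ref{local}.
  Therefore, \(g(h)\) defines an idempotent over \(B/I\) that maps to~\(p\).
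\end{proof}

\section{Delooping by cones}\label{s:cone}

We adapt the construction of~\cite[Section~4]{Aoki}.
We need it in three forms, so we isolate the properties that matter:

\begin{definition}
  A \emph{cone} over a unital Banach algebra~\(A\) consists of
  a unital Banach algebra~\(B\), an idempotent \(e\in B\),
  and an isomorphism of Banach algebras \(A\simeq eBe\),
  such that \(K_{n}(B)\) and \(\Kt_{n}(B)\) vanish for \(n\leq0\).
\end{definition}

\begin{theorem}\label{cones}
  Each of the following algebras~\(B\),
  with the projection~\(e\) onto the zeroth coordinate,
  is a cone over~\(A\):
  \begin{enumerate}
    \item
      for a unital Banach algebra~\(A\),
      the bounded right \(A\)-linear operators on \(E=\ell^{1}(\NN;A)\);
    \item
      for a unital C*-algebra~\(A\),
      the adjointable operators on the Hilbert module \(E=\ell^{2}(\NN;A)\);
    \item
      for a von Neumann algebra~\(A\) acting on~\(H\),
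      the algebra \(A\mathbin{\overline{\otimes}}\mathcal{B}(\ell^{2}(\NN))\)
      acting on \(E=\ell^{2}(\NN;H)\).
  \end{enumerate}
\end{theorem}

\begin{theorem}\label{corner}
  Let \(e\) be an idempotent of a unital ring~\(B\).
  The inclusion induces an isomorphism \(K_{n}(eBe)\to K_{n}(BeB)\)
  for every \(n\leq0\).
\end{theorem}

Together with the long exact sequences, this gives the following:

\begin{corollary}\label{deloop}
  Let \((B,e)\) be a cone over~\(A\) and put \(I=BeB\).
  For \(n\leq0\), we have isomorphisms
  \[
    K_{n}(B/I)\xrightarrow{\partial}K_{n-1}(I)\leftarrow K_{n-1}(A)
    \qquad\text{and}\qquad
    \Kt_{n}(B/\cl{I})\xrightarrow{\partial}\Kt_{n-1}(\cl{I}).
  \]
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{cones}]
  In each case \(eBe\) is~\(A\).
  The vanishing is the usual swindle for infinite sum rings~\cite{Wagoner72}.
  A bijection \(\NN\simeq\NN\times\NN\) identifies~\(E\)
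  with the completed sum of countably many copies of~\(E\).
  Letting \(b\in B\) act on every copy
  defines a continuous unital endomorphism~\(\varphi\) of~\(B\).
  Splitting off the zeroth copy gives an isomorphism \(E\oplus E\simeq E\)
  whose components, and those of its inverse, lie in~\(B\).
  It conjugates \(b\oplus\varphi(b)\) to \(\varphi(b)\) for all~\(b\).
  Hence \(\mathrm{id}+\varphi_{*}=\varphi_{*}\)
  on \(K_{n}(B)\) and on \(\Kt_{n}(B)\), and these groups vanish.
\end{proof}

Theorem~\ref{corner} is a form of Morita invariance.
Since \(BeB\) need not have local units, we include a proof.

\begin{proof}[Proof of Theorem~\ref{corner}]
  Forming \(eBe\) and \(BeB\) commutes with adjoining \(t\), \(t^{-1}\), or both.
  By Theorem~\ref{bass} and descending induction on~\(n\),
  it is enough to treat \(n=0\).
  Put \(A=eBe\), \(I=BeB\), and \(\Lambda=\ZZ\oplus I\).

  We begin with surjectivity.
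  We have \(e\Lambda e=A\) and \(I=IeI\).
  If a finitely generated right \(\Lambda\)-module~\(C\) satisfies \(C=CI\),
  then it is generated by finitely many elements of~\(Ce\),
  so it is a quotient of \((e\Lambda)^{l}\) for some~\(l\).
  If \(C\) is moreover projective,
  then it is the image of an idempotent in \(\Mat_{l}(A)\),
  and its class comes from \(K_{0}(A)\).

  Any class in \(K_{0}(I)\) has the form \([P]-r[\Lambda]\),
  where \(P\) is finitely generated projective and \(P/PI\simeq\ZZ^{r}\).
  Lift this isomorphism to a map \(\Lambda^{r}\to P\).
  Its cokernel~\(C\) satisfies \(C=CI\),
  so we obtain a split surjection \(\Lambda^{r}\oplus(e\Lambda)^{l}\to P\).
  This surjection is bijective modulo~\(I\),
  and hence its kernel~\(P'\) satisfies \(P'=P'I\).
  Therefore, \([P]-r[\Lambda]=l[e\Lambda]-[P']\) comes from \(K_{0}(A)\).

  We turn to injectivity.
  Consider a row \(\beta=(e,\beta_{2},\dots,\beta_{m})\)
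  with \(\beta_{i}\in(1-e)Be\)
  and a column \(\alpha=(e,\alpha_{2},\dots,\alpha_{m})^{\mathrm{T}}\)
  with \(\alpha_{i}\in eB(1-e)\).
  The matrix \(\gamma=\alpha\beta\) lies in \(\Mat_{m}(A)\),
  so \(I_{\beta,\alpha}=\beta\Mat_{m}(A)\alpha\) is a subring of~\(I\)
  containing~\(A\).
  These subrings form a directed family,
  since we can concatenate rows and columns.
  Their union is~\(I\), as we see by writing
  \(be=ebe+(1-e)be\) and \(eb'=eb'e+eb'(1-e)\) in a product \(beb'\).
  It thus suffices to show that
  \(K_{0}(A)\to K_{0}(I_{\beta,\alpha})\) is injective.

  Let \(S\) be the abelian group \(\Mat_{m}(A)\)
  with the multiplication \(X\circ Y=X\gamma Y\).
  The first row and the first column of~\(\gamma\) are \((e,0,\dots,0)\).
  We have ring homomorphisms
  \[
    \iota\colon A\to S,\quad a\mapsto aE_{11};\qquad
    \pi\colon S\to I_{\beta,\alpha},\quad X\mapsto\beta X\alpha;\qquad
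    \rho\colon S\to\Mat_{m}(A),\quad X\mapsto X\gamma.
  \]
  The composite \(\rho\iota\) is the corner embedding of the unital ring~\(A\),
  so \(K_{0}(\iota)\) is injective.
  The map~\(\pi\) is surjective.
  Its kernel has cube zero,
  because \(Y\circ X\circ Z=Y\alpha\,\pi(X)\,\beta Z\).
  So \(K_{0}(\pi)\) is bijective.
  As \(\pi\iota\) is the inclusion, the claim follows.
\end{proof}

\section{\texorpdfstring{\(K_{-1}\)}{K-1} of Banach algebras and C*-algebras}\label{s:one}

Let \((B,e)\) be a cone over~\(A\) and put \(I=BeB\).
By Theorem~\ref{comparison} and Corollary~\ref{deloop},
we have a commutative diagram
\begin{equation}\label{square}
  \begin{tikzcd}
    K_{0}(B/I)\ar[r,"\partial","\simeq"']\ar[d,"q"']&
    K_{-1}(I)\ar[d]&
    K_{-1}(A)\ar[l,"\simeq"]\ar[d,"c"]\\
    K_{0}(B/\cl{I})\ar[r,"\partial","\simeq"']&
    \Kt_{-1}(\cl{I})&
    \Kt_{-1}(A)\rlap{,}\ar[l,"j"]
  \end{tikzcd}
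\end{equation}
where the middle vertical arrow is the composite
\(K_{-1}(I)\to K_{-1}(\cl{I})\to\Kt_{-1}(\cl{I})\)
and \(j\) is induced by the inclusion.
It identifies \(j\circ c\) with~\(q\).

\begin{proof}[Proof of Theorem~\ref{inj}]
  By Remark~\ref{unital}, we may assume that \(A\) is unital.
  Take the cone of Theorem~\ref{cones}(1).
  The sequence
  \[
    K_{0}(\cl{I}/I)\to K_{0}(B/I)\xrightarrow{q}K_{0}(B/\cl{I})
  \]
  is exact, and its first term vanishes by Theorem~\ref{radical}.
  Hence \(q\) is injective.
  By~\eqref{square}, so is \(j\circ c\), and therefore so is~\(c\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  We first treat a C*-algebra~\(A\), which we may assume to be unital.
  The map~\(c\) is injective by Theorem~\ref{inj}.
  Its surjectivity is Karoubi's result, which we recover as follows.
  Take the cone of Theorem~\ref{cones}(2).
  Then \(\cl{I}\) is the ideal \(A\otimes\Cpt\) of compact operators
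  on \(\ell^{2}(\NN;A)\), so \(j\) is bijective.
  Since \(q\) is surjective by Theorem~\ref{lift},
  \eqref{square} shows that \(c\) is surjective.

  Now let \(I\) be any ideal of a C*-algebra.
  The map \(K_{-1}(I)\to K_{-1}(\cl{I})\) is injective
  by Theorems~\ref{bass} and~\ref{radical}.
  So \(K_{-1}(I)\to\Kt_{-1}(\cl{I})\) is injective as well.

  For a positive element \(h\in\cl{I}\),
  write \(D(h)\) for the closure of \(h\cl{I}h\).
  These hereditary C*-subalgebras form a directed family with union~\(\cl{I}\).
  Each \(D(h)\) is the closure of the increasing union of the algebras
  \(D(h_{n})\), where \(h_{n}=\max(h-1/n,0)\).
  Since \(\Kt\) commutes with inductive limits,
  a given class in \(\Kt_{-1}(\cl{I})\) comes from some \(D=D(h_{n})\).
  By the first paragraph, it comes from \(K_{-1}(D)\).
  The element \(k=\min(nh,1)\) of~\(\cl{I}\)
  satisfies \(xk=x\) for all \(x\in D\).
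  By Lemma~\ref{local}, we get \(D\subset I\),
  so the class comes from \(K_{-1}(I)\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
  The first sentence holds for \(\Kt_{-1}\),
  and hence for \(K_{-1}\) by Theorem~\ref{main}.
  For the second, apply the five lemma to the map from
  \[
    0\to K_{0}(A)/m\to K_{0}(A;\ZZ/m)\to K_{-1}(A)[m]\to0
  \]
  to the same sequence for \(\Kt\).
\end{proof}

\section{Recollection: semihereditary rings}\label{s:semi}

Both parts of Theorem~\ref{sharp} rest on the same vanishing theorem.

\begin{definition}
  A unital ring is \emph{(right) semihereditary}
  if all its finitely generated right ideals are projective.
\end{definition}

\begin{example}\label{prufer}
  A commutative domain is semihereditary
  if its nonzero finitely generated ideals are invertible.
\end{example}

\begin{example}\label{kernel}
  Suppose that the kernel of every \(x\in\Mat_{n}(R)\) acting on \(R^{n}\)
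  is a direct summand, for every~\(n\).
  Then the image of every such~\(x\) is projective.
  Taking matrices with a single nonzero row,
  we see that \(R\) is semihereditary.
\end{example}

\begin{theorem}[Schlichting]\label{schlichting}
  If \(R\) is semihereditary, then \(K_{-1}(R)=0\).
\end{theorem}

\begin{proof}
  Finitely presented right \(R\)-modules form an abelian category,
  and each has a resolution of length at most one
  by finitely generated projectives.
  So the bounded derived category of this abelian category
  is the category of perfect complexes over~\(R\).
  By~\cite{Schlichting06},
  \(K_{-1}\) of every small abelian category vanishes.
\end{proof}

\section{Beurling algebras and von Neumann algebras}\label{s:sharp}

From now on, all algebras are complex.
We derive Theorem~\ref{sharp} from the following three statements:

\begin{theorem}\label{regular}
  For \(1<s\leq2\), the map
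  \(K_{-1}(A_{s})\to\Kt_{-1}(C(\TT))\) is surjective.
\end{theorem}

\begin{theorem}\label{quasi}
  For \(0<s\leq1\), the map
  \(K_{-1}(A_{s})\to\Kt_{-1}(C(\TT))\) is zero.
\end{theorem}

\begin{theorem}\label{vn}
  For every von Neumann algebra~\(M\), the group \(K_{-2}(M)\) vanishes.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{sharp}]
  Put \(w(x)=x/\log^{s}(3+x)\) for \(x\geq0\).
  The function~\(w\) is nondecreasing,
  since \(\log(3+x)\geq2x/(3+x)\),
  and \(w(x)/x\) decreases to~\(0\).
  Hence \(w\) is subadditive,
  and \(A_{s}\) is a commutative Banach algebra with spectrum~\(\TT\).
  The Gelfand transform of a commutative Banach algebra
  induces an isomorphism on~\(\Kt\) (see~\cite{Taylor76}),
  so \(\Kt_{-1}(A_{s})\simeq\Kt_{-1}(C(\TT))\simeq\ZZ\).
  By Theorem~\ref{inj}, \(K_{-1}(A_{s})\) injects into this group.
  Now (1) follows from Theorems~\ref{regular} and~\ref{quasi}.

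  For (2), let \(\tau\) be a tracial state on~\(A\)
  and let \(M\) be the von Neumann algebra generated by its GNS representation.
  Then \(\tau\) extends to a trace on~\(M\).
  By the naturality of~\(c\) and of Bott periodicity, the composite
  \[
    K_{-2}(A)\xrightarrow{c}\Kt_{-2}(A)\simeq K_{0}(A)\xrightarrow{\tau}\RR
  \]
  factors through \(K_{-2}(M)\), which is zero by Theorem~\ref{vn}.
  Since \(\tau(1)=1\), the class of the unit is not in the image of~\(c\).
\end{proof}

The threshold \(s=1\) comes from two classical theorems.
We start with the side on which there are partitions of unity:

\begin{proof}[Proof of Theorem~\ref{regular}]
  We have \(\sum_{n\geq1}w(n)/n^{2}<\infty\).
  By the theorem of Beurling and Domar~\cite{Domar56},
  this condition makes \(A_{s}\) a regular Banach algebra.
  Thus for any two disjoint closed subsets of~\(\TT\),
  some function in~\(A_{s}\) is \(1\) on the first and \(0\) on the second.

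  Let \(Z_{+}\) and \(Z_{-}\) be the closed upper and lower half circles,
  and let \(I_{\pm}\subset A_{s}\) be the ideal of functions
  vanishing on~\(Z_{\pm}\).
  Choose \(\chi\in A_{s}\) equal to \(1\) near \(z=1\) and to \(0\) near \(z=-1\).
  The support of \(\chi^{2}-\chi\) meets \(Z_{+}\)
  in a compact set disjoint from~\(Z_{-}\).
  Choose \(\psi\in A_{s}\) equal to \(1\) on this set and to \(0\) on~\(Z_{-}\).
  Then \((\chi^{2}-\chi)\psi\in I_{-}\) and \((\chi^{2}-\chi)(1-\psi)\in I_{+}\).
  So \(\chi\) is idempotent modulo \(I_{+}+I_{-}\).

  As \(I_{+}\cap I_{-}=0\), restriction of functions gives a map of extensions
  \[
    \begin{tikzcd}
      I_{-}\ar[r]\ar[d]&A_{s}/I_{+}\ar[r]\ar[d]&A_{s}/(I_{+}+I_{-})\ar[d]\\
      C_{0}(Z_{+}\setminus\{\pm1\})\ar[r]&C(Z_{+})\ar[r]&C(\{\pm1\})\rlap{.}
    \end{tikzcd}
  \]
  In the lower row, the topological boundary of the idempotent \((1,0)\)
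  generates \(\Kt_{-1}(C_{0}(Z_{+}\setminus\{\pm1\}))\),
  and extension by zero maps this group isomorphically
  onto \(\Kt_{-1}(C(\TT))\).
  Hence the image of \(\partial[\chi]\in K_{-1}(I_{-})\) in \(K_{-1}(A_{s})\)
  maps to a generator.
\end{proof}

On the other side, we use Denjoy's case of the Denjoy--Carleman theorem
(see~\cite[Theorem~19.11]{Rudin87}):
If a smooth function~\(f\) on the circle satisfies
\(\lVert f^{(k)}\rVert_{\infty}\leq(Ck\log k)^{k}\)
for a constant~\(C\) and all large~\(k\),
and if \(f\) vanishes to infinite order at a point, then \(f=0\).

\begin{lemma}\label{order}
  For \(s\leq1\), every nonzero \(f\in A_{s}\) is smooth
  and has finite order of vanishing at every point.
\end{lemma}

\begin{proof}
  We have \(w(n)\geq n/\log(3+n)\).
  Differentiating the Fourier series with respect to the angle,
  we see that \(f\) is smooth and that
  \[
    \lVert f^{(k)}\rVert_{\infty}
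    \leq\lVert f\rVert_{A_{s}}\sup_{n\geq0}n^{k}\exp\bigl(-n/\log(3+n)\bigr).
  \]
  Let \(k\) be large.
  For \(n\geq k^{4}\), we have \(n/\log(3+n)\geq n^{1/4}\log n\geq k\log n\),
  so the term is at most~\(1\).
  For \(n\leq k^{4}\), we have \(\log(3+n)\leq5\log k\),
  so the term is at most \(n^{k}\exp(-n/(5\log k))\leq(5k\log k)^{k}\).
  Denjoy's theorem therefore applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quasi}]
  By Lemma~\ref{order}, \(A_{s}\) is a domain,
  and the order of vanishing at \(z\in\TT\)
  extends to a valuation \(\ord_{z}\) on its field of fractions~\(F\).
  Let \(R\subset F\) be the intersection of all these valuation rings.
  A nonzero element of~\(A_{s}\) has finitely many zeros,
  so by Taylor's formula every element of~\(R\)
  defines a continuous function on~\(\TT\).
  Hence \(A_{s}\to C(\TT)\) factors through the ring~\(R\).
  By Theorem~\ref{schlichting}, it remains to show that \(R\) is semihereditary.

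  Complex conjugation preserves~\(A_{s}\) and extends to~\(F\).
  For nonzero \(f_{1},\dots,f_{n}\in R\), put \(h=\sum_{i}f_{i}\cl{f_{i}}\).
  The leading coefficients of the summands at any point are positive,
  so \(h\neq0\) and \(\ord_{z}h=2\min_{i}\ord_{z}f_{i}\) for all~\(z\).
  Thus the elements \(f_{i}\cl{f_{j}}/h\) lie in~\(R\),
  and those with \(i=j\) add up to~\(1\).
  This shows that the fractional ideal generated by the \(\cl{f_{j}}/h\)
  is inverse to \((f_{1},\dots,f_{n})\).
  We conclude by Example~\ref{prufer}.
\end{proof}

Finally, we return to the delooping.
The argument below is modeled on the standard proof
that von Neumann algebras themselves are semihereditary;
see~\cite[Chapter~6]{Luck02}.

\begin{proof}[Proof of Theorem~\ref{vn}]
  Take the cone \((B,e)\) over~\(M\) of Theorem~\ref{cones}(3)
  and put \(I=BeB\).
  By Corollary~\ref{deloop}, we have \(K_{-2}(M)\simeq K_{-1}(B/I)\).
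  By Theorem~\ref{schlichting},
  it suffices to verify the condition of Example~\ref{kernel} for \(B/I\).

  For a matrix~\(y\) over~\(B\),
  write \(r(y)\) for the projection onto the orthogonal complement of its kernel.
  We claim that \(y\in I\) implies \(r(y)\in I\).
  Write \(y=\beta\alpha\), where \(\beta\) is a row over~\(B\)
  and \(\alpha\) is a column with entries in~\(eB\).
  The partial isometry~\(v\) in the polar decomposition of~\(\alpha\)
  also has entries in~\(eB\), so \(r(\alpha)=v^{*}v\) lies in~\(I\).
  Since \(r(y)\leq r(\alpha)\), we get \(r(y)=r(y)r(\alpha)\in I\).

  Now let \(x\in\Mat_{n}(B)\) and put \(p=r(x)\).
  Suppose that a column \(\xi\in B^{n}\) satisfies \(x\xi\in I^{n}\).
  Then \(y=(x\xi)^{*}(x\xi)\) lies in~\(I\)
  and has the same kernel as~\(p\xi\).
  By the claim, \(p\xi=p\xi\,r(y)\) lies in~\(I^{n}\).
  Conversely, \(p\xi\in I^{n}\) implies \(x\xi=xp\xi\in I^{n}\).
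  The kernel of~\(x\) on \((B/I)^{n}\) is therefore
  the direct summand \((1-p)(B/I)^{n}\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aoki}
K.~Aoki, \emph{Rosenberg's conjecture for the first negative \(K\)-group},
arXiv:2409.09651.

\bibitem{AokiSolid}
K.~Aoki, \emph{(Semi)topological \(K\)-theory via solidification},
arXiv:2409.01462.

\bibitem{Bass68}
H.~Bass, \emph{Algebraic \(K\)-theory}, Benjamin, 1968.

\bibitem{CortinasPhillips}
G.~Corti\~nas and N.~C. Phillips,
\emph{Algebraic \(K\)-theory and properly infinite C*-algebras},
arXiv:1402.3197.

\bibitem{CortinasThom12}
G.~Corti\~nas and A.~Thom,
\emph{Algebraic geometry of topological spaces~I},
Acta Math. 209 (2012), 83--131.

\bibitem{Domar56}
Y.~Domar,
\emph{Harmonic analysis based on certain commutative Banach algebras},
Acta Math. 96 (1956), 1--66.

\bibitem{Drinfeld06}
V.~Drinfeld,
\emph{Infinite-dimensional vector bundles in algebraic geometry: an introduction},
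in: The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006, 263--304.

\bibitem{Karoubi79}
M.~Karoubi,
\emph{\(K\)-th\'eorie alg\'ebrique de certaines alg\`ebres d'op\'erateurs},
in: Alg\`ebres d'op\'erateurs, Lecture Notes in Math. 725, Springer, 1979, 254--290.

\bibitem{KaroubiWodzicki13}
M.~Karoubi and M.~Wodzicki,
\emph{Algebraic and Hermitian \(K\)-theory of \(\Cpt\)-rings},
Q. J. Math. 64 (2013); arXiv:1310.4123.

\bibitem{Luck02}
W.~L\"uck,
\emph{\(L^{2}\)-invariants: theory and applications to geometry and \(K\)-theory},
Springer, 2002.

\bibitem{Pedersen79}
G.~K. Pedersen, \emph{C*-algebras and their automorphism groups},
Academic Press, 1979.

\bibitem{Rosenberg90}
J.~Rosenberg, \emph{\(K\) and \(KK\): topology and operator algebras},
in: Proc. Sympos. Pure Math. 51, Part~1, Amer. Math. Soc., 1990, 445--480.

\bibitem{Rosenberg97}
J.~Rosenberg, \emph{The algebraic \(K\)-theory of operator algebras},
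\(K\)-Theory 12 (1997), 75--99.

\bibitem{Rosenberg05}
J.~Rosenberg,
\emph{Comparison between algebraic and topological \(K\)-theory
for Banach algebras and C*-algebras},
in: Handbook of \(K\)-theory, Springer, 2005, 843--874.

\bibitem{Rudin87}
W.~Rudin, \emph{Real and complex analysis}, 3rd ed., McGraw-Hill, 1987.

\bibitem{Schlichting06}
M.~Schlichting, \emph{Negative \(K\)-theory of derived categories},
Math. Z. 253 (2006), 97--134.

\bibitem{SuslinWodzicki92}
A.~A. Suslin and M.~Wodzicki, \emph{Excision in algebraic \(K\)-theory},
Ann. of Math. 136 (1992), 51--122.

\bibitem{Taylor76}
J.~L. Taylor,
\emph{Topological invariants of the maximal ideal space of a Banach algebra},
Adv. Math. 19 (1976), 149--206.

\bibitem{Wagoner72}
J.~B. Wagoner, \emph{Delooping classifying spaces in algebraic \(K\)-theory},
Topology 11 (1972), 349--370.

\bibitem{Weibel13}
C.~A. Weibel, \emph{The \(K\)-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

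\end{thebibliography}

\end{document}
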